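\documentclass{amsart}
\usepackage{amssymb}
\usepackage{euscript}
\usepackage{hyperref}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\thesubsection) #1.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\scrA}{\EuScript A}
\newcommand{\scrP}{\EuScript P}
\newcommand{\scrQ}{\EuScript Q}
\newcommand{\scrS}{\EuScript S}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\CC}{\mathit{CC}}
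\newcommand{\Nat}{\mathit{Nat}}
\newcommand{\gr}{\mathit{gr}}
\newcommand{\re}{\mathrm{re}}
\newcommand{\im}{\mathrm{im}}
\newcommand{\bfk}{\mathbf{k}}
\newcommand{\iso}{\cong}
\newcommand{\htp}{\simeq}

\title[DECOMPOSITION OF THE DIAGONAL]{Lefschetz fibrations and the decomposition of the diagonal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The twisted open-closed string maps of an exact symplectic Lefschetz fibration are isomorphisms, for every automorphism of the fibration. This proves a conjecture of Seidel. As a consequence, fixed point Floer cohomology computes the natural transformations from any power of the Serre functor to the identity.
\end{abstract}

\section{Introduction}
The Floer cohomology of the monodromy of a Lefschetz fibration produces natural transformations in its Fukaya category. Our aim is to turn that construction into a computation of all such transformations. The main step is a general theorem about open-closed string maps.

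\subsection{Natural transformations}
We work in the framework of \cite{II}. Let $\pi: E^{2n} \rightarrow \bC$ be an exact symplectic Lefschetz fibration, whose fibre $M$ is a Liouville domain, and let $\mu$ be its monodromy at infinity. A basis of Lefschetz thimbles $L_1,\dots,L_m$ determines a directed $A_\infty$-algebra $\scrA$ over a field $\bK$. The bimodule $\scrS = \scrA^\vee[-n]$ represents the Serre functor, up to a shift. Set
\begin{equation}
\Nat_k^* = H^*\big(\mathit{hom}_{[\scrA,\scrA]}(\scrS^{\otimes_{\scrA} k},\scrA)\big), \quad k \geq 0,
\end{equation}
so that $\Nat_0^* = \HH^*(\scrA,\scrA)$. Fixed point Floer cohomology in $M$ involves a perturbation by the time $\epsilon$ Reeb flow on $\partial M$. We call $\epsilon$ {\em admissible} if that map has no fixed points. Our starting point is:

\begin{theorem}[{Seidel \cite[Theorem 1.2]{II}}] \label{th:old}
For small $\epsilon>0$, there is a canonical map
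\[
\Xi: \HF^{*+2}(\mu,\epsilon) \longrightarrow \Nat_1^*.
\]
\end{theorem}

This says nothing about the kernel or cokernel of $\Xi$. It is also restricted to small $\epsilon$, and to $k = 1$. To go further, one needs two kinds of Floer groups of the total space, both from \cite{II}. The groups $\HF^*(E,\gamma,\epsilon)$ use a Hamiltonian which rotates the base by $\gamma \notin 2\pi\bZ$ at infinity. The groups $\HF^*(\phi,\delta,\epsilon)$ are associated to an automorphism $\phi$ of $E$, perturbed so that it translates the base by $i\delta \neq 0$ at infinity. The basic example of an automorphism is the global monodromy $\nu$, which is a full rotation at infinity.

\begin{theorem} \label{th:main}
Take any $k \geq 0$ and any admissible $\epsilon$.

(i) For $\delta \ll 0$, the dual of the open-closed string map is an isomorphism
\begin{equation} \label{eq:main-iso}
\HF^*(\nu^{k+1},\delta,\epsilon) \iso \Nat_k^*.
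\end{equation}

(ii) For $\gamma \in (2\pi k,2\pi(k+1))$, there is a long exact sequence
\begin{equation} \label{eq:main-les}
\cdots \xrightarrow{\partial} \HF^*(E,\gamma,\epsilon) \longrightarrow \Nat_k^* \longrightarrow \HF^{*+2k+1}(\mu^{k+1},\epsilon) \xrightarrow{\partial} \cdots
\end{equation}

(iii) Let $k = 1$, with $\epsilon>0$ small. Then $\HF^{*+2}(\mu,\epsilon)$ is a direct summand of $\HF^*(E,\gamma,\epsilon)$, and $\Xi$ is the restriction to that summand of the map in \eqref{eq:main-les}. Hence, $\mathit{ker}(\Xi) = \HF^{*+2}(\mu,\epsilon) \cap \mathit{im}(\partial)$, and there is an exact sequence
\[
0 \rightarrow \frac{\HF^*(E,\gamma,\epsilon)}{\HF^{*+2}(\mu,\epsilon) + \mathit{im}(\partial)} \longrightarrow \mathit{coker}(\Xi) \longrightarrow \mathit{ker}\big(\partial \,|\, \HF^{*+3}(\mu^2,\epsilon)\big) \rightarrow 0.
\]
\end{theorem}

The case $k = 0$ gives the sequence predicted in \cite[Conjecture 6.1]{mutation}:

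\begin{corollary} \label{th:hochschild}
For small $\epsilon>0$, there is a long exact sequence
\[
\cdots \rightarrow \HF^*(\mu,\epsilon) \longrightarrow H^*(E) \longrightarrow \HH^*(\scrA,\scrA) \longrightarrow \HF^{*+1}(\mu,\epsilon) \rightarrow \cdots
\]
\end{corollary}

For a fibration obtained from an anticanonical Lefschetz pencil, \cite[Theorem 1.3]{II} constructs an element $\sigma \in \Nat_1^0$, which comes from the fibre at infinity. Mirror symmetry suggests that $\Nat_1^0$ consists of the anticanonical sections on the mirror. In those terms, the next statement says that the complete anticanonical system is a pencil.

\begin{corollary} \label{th:pencil}
For an anticanonical Lefschetz pencil with connected fibre, $\Nat_1^0$ is two-dimensional. A basis consists of $\sigma$ and the image of $1 \in H^0(E)$.
\end{corollary}

\subsection{Open-closed string maps}
An automorphism $\phi$ determines an $\scrA$-bimodule $\scrP_{\phi,\delta,\epsilon}$, made up of the Floer complexes of the pairs $(\phi(L_i),L_j)$ with perturbation $(\delta,\epsilon)$. Given $\phi_1,\dots,\phi_r$, write $\scrP_\alpha = \scrP_{\phi_\alpha,\delta,\epsilon}$. If $r\epsilon$ is admissible, there is an open-closed string map
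\begin{equation} \label{eq:oc}
\HH_*(\scrA,\scrP_r \otimes_{\scrA} \cdots \otimes_{\scrA} \scrP_1) \longrightarrow \HF^{*+n}(\phi_r \cdots \phi_1,r\delta,r\epsilon).
\end{equation}
For $r = 1,2$, this is defined in \cite[Section 7d]{II}. The general case is no different, see Section \ref{subsec:equations}.

\begin{theorem} \label{th:oc}
For any $r \geq 1$ and any automorphisms $\phi_1,\dots,\phi_r$, the map \eqref{eq:oc} is an isomorphism for all sufficiently large $\delta$.
\end{theorem}

The case $r = 1$ is \cite[Conjecture 7.17]{II}, and the extension to all $r$ was proposed in the last remark of that paper. Note that $M$ need not be Weinstein, and that no assumption is made on its Fukaya category. Exactness, on the other hand, is used throughout.

\subsection{Earlier work, and the idea of the proof}
Open-closed string maps for Lefschetz fibrations are surveyed in \cite[Section 1b]{IVhalf}. Perutz constructed a version of the map to Hochschild cohomology. Abouzaid and Ganatra, in unpublished work, introduced a Cardy relation in this context, and derived a split-generation criterion. Bai and Seidel have announced results on twisted Cardy relations \cite{bai}. Such relations address the injectivity of \eqref{eq:oc}, which is the property invoked in \cite[Proposition 2.5]{VIII} to show that $\Nat_k^*$ vanishes in negative degrees for anticanonical pencils. Theorem \ref{th:oc} gives surjectivity as well, and its proof does not use the Cardy relation. For untwisted maps, there is the local-to-global criterion of \cite{gps}. Working in the fibre, Zhang \cite{zhang} obtained an exact sequence for $\HF^*(\mu,\epsilon)$ related to Corollary \ref{th:hochschild}, assuming nondegeneracy of the Fukaya category of $M$. That paper also records an announcement by Ma'u and Perutz concerning the same sequence.

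Our geometric starting point is an observation of Donaldson \cite[Remark 18.28]{book}: the graph of the Hamiltonian flow of $\re(\pi)$, for a long time, approximates a union of products of Lefschetz thimbles. Wang \cite{wang} implemented this for Floer cohomology of closed Lagrangian submanifolds, by stretching the neck in the complex gradient flow equation, and filtering by action. We use the same filtration, but apply it to both sides of \eqref{eq:oc}. Instead of stretching, we concentrate the flow on seams of the Riemann surface. In the limit, the surface gets cut open along the seams, and the open-closed string map turns into a composition of morphisms between thimbles. A form of the Yoneda Lemma then finishes the proof.

The definitions and sign conventions are those of \cite{II}. In particular, all groups are $\bZ/2$-graded, and $\bZ$-graded if $E$ has a symplectic Calabi-Yau structure. We take for granted the standard transversality and gluing theory, including the fact that \eqref{eq:oc} is independent of the perturbation data.

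\section{Homological algebra}
Write $\scrA(i,j)$ for the morphisms from the $i$-th to the $j$-th object, and similarly for bimodules. Directedness means that $\scrA(i,i) = \bK$, and $\scrA(i,j) = 0$ for $i>j$. The index $\alpha \in \{1,\dots,r\}$ is always considered cyclically.

\begin{lemma} \label{th:yoneda}
Let $\scrQ_1,\dots,\scrQ_r$ be $\scrA$-bimodules. Suppose that there are $k_1,\dots,k_r$ such that, for all $\alpha$ and $i$:
\begin{itemize}
\item $\scrQ_\alpha(i,j)$ is acyclic for $j<k_\alpha$;
\item $\mu^{1;1;0}: \scrA(k_\alpha,j) \otimes \scrQ_\alpha(i,k_\alpha) \rightarrow \scrQ_\alpha(i,j)$ is a quasi-isomorphism for $j>k_\alpha$.
\end{itemize}
Then the following inclusion is a quasi-isomorphism:
\begin{equation} \label{eq:inclusion}
\textstyle\bigotimes_\alpha \scrQ_\alpha(k_{\alpha-1},k_\alpha) \hookrightarrow \CC_*(\scrA,\scrQ_r \otimes_{\scrA} \cdots \otimes_{\scrA} \scrQ_1).
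\end{equation}
\end{lemma}

\begin{proof}
As a vector space, the reduced Hochschild complex is the direct sum, over all $(i_1,\dots,i_r)$, of $\bigotimes_\alpha B_\alpha(i_{\alpha-1},i_\alpha)$, where
\[
B_\alpha(i',i) = \bigoplus_{j_0 < \cdots < j_d = i} \scrA(j_{d-1},j_d) \otimes \cdots \otimes \scrA(j_0,j_1) \otimes \scrQ_\alpha(i',j_0)[d].
\]
A term of the differential involving $\mu_{\scrQ_\alpha}^{s;1;t}$ with $t>0$ strictly decreases $i_{\alpha-1}$. The other terms preserve all the $i_\alpha$, and make each $B_\alpha(i',i)$ into a complex. Filter by $\sum_\alpha i_\alpha$. It is then enough to show that $B_\alpha(i',i)$ is acyclic for $i \neq k_\alpha$, and that $\scrQ_\alpha(i',k_\alpha) \hookrightarrow B_\alpha(i',k_\alpha)$ is a quasi-isomorphism.

The summands with $j_0 \geq k_\alpha$ form a subcomplex. The quotient is acyclic, by the first assumption and the length filtration. The subcomplex is zero for $i<k_\alpha$, and equals $\scrQ_\alpha(i',k_\alpha)$ for $i = k_\alpha$. For $i>k_\alpha$, filter it by the number of those $j_0,\dots,j_d$ which exceed $k_\alpha$. Apart from the internal differentials of the factors, the only term which preserves that number is $\mu^{1;1;0}$, applied when $j_0 = k_\alpha$. Hence, the associated graded complex is a direct sum of mapping cones of the maps in the second assumption, tensored with other complexes. This is acyclic.
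\end{proof}

\section{Long flows}

\subsection{Geometric data}
We recall what is needed from \cite[Setups 5.1, 6.1 and 7.16]{II}.

\begin{setup}
(i) The map $\pi$ is proper. A neighbourhood of $\partial E$ is identified with the product of $\bC$ and a collar in $M$. On that collar, we have the Liouville form $\theta_M$ and the radial function $\rho_M$. Outside the preimage of a disc, the symplectic connection is flat, and $E$ is locally the symplectic product $\bC \times M$. The critical points are $p_1,\dots,p_m$, with distinct values $c_1,\dots,c_m$.

(ii) An automorphism is an exact symplectomorphism of $E$, which has the form $\phi_{\bC} \times \mathit{id}$ near $\partial E$, and $\mathit{id} \times \phi_M$ at infinity.

(iii) Near $\partial E$, almost complex structures are of the form $J_{\bC} \times J_{M,y}$, with $\theta_M \circ J_{M,y} = d\rho_M$. At infinity, they are locally of the form $i \times J_{M,y}$, and invariant under parallel transport in imaginary direction.

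(iv) The thimble $L_k$ lies over a path $l_k$ starting at $c_k$. All $c_k$ lie in a half-plane $\{\re < C\}$, in whose closure the paths are disjoint. Over $\{\re \geq C\}$, the paths are graphs of functions $\iota_k$, with $\iota_1(C) < \cdots < \iota_m(C)$. These functions are eventually equal to constants $o_1 > \cdots > o_m$.
\end{setup}

The Hamiltonian $\delta\,\re(y)$ generates translation by $i\delta$. Inputs of Floer-theoretic operations lie at $s \rightarrow +\infty$, and the differential increases the action.

Fix $\phi_1,\dots,\phi_r$ and $\epsilon$. Take $C'>C$ such that $\iota_1 < \cdots < \iota_m$ holds on $[C,C']$. Choose numbers $C' > b_{\alpha,1} > \cdots > b_{\alpha,m} > C$, in such a way that the sums
\begin{equation} \label{eq:weights}
b(\bfk) = \textstyle\sum_\alpha b_{\alpha,k_\alpha}, \quad \bfk = (k_1,\dots,k_r) \in \{1,\dots,m\}^r,
\end{equation}
are pairwise distinct. Let $\lambda_{\alpha,k}$ be a path which leaves $c_k$ transversally to $l_k$, runs closely alongside $l_k$ on its left, and then turns upwards to follow the line $\{\re = b_{\alpha,k}\}$. For fixed $\alpha$, these paths are mutually disjoint. Moreover,
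\begin{equation} \label{eq:disjoint}
\lambda_{\alpha,k} \cap l_j = \emptyset \;\; \text{ for $j<k$}, \qquad \lambda_{\alpha,k} \cap l_k = \{c_k\}.
\end{equation}

By shrinking the paths along themselves, one finds a compactly supported diffeomorphism $w_\alpha$ of $\bC$ which takes each $\lambda_{\alpha,k}$ to a vertical ray. Set
\[
F_\alpha = \re(w_\alpha \circ \pi).
\]
This equals $\re(\pi)$ at infinity, and $F_\alpha(p_k) = b_{\alpha,k}$. Away from the $p_k$, its Hamiltonian vector field is horizontal. The horizontal subspaces are symplectic, and their orientation agrees with that of the base at infinity, hence everywhere. It follows that $\im(w_\alpha \circ \pi)$ increases strictly along nonconstant flow lines. The Hessian of $F_\alpha$ at $p_k$ is the real part of a nondegenerate complex quadratic form, so $p_k$ is a hyperbolic zero of the vector field. Its unstable manifold is the thimble $\Lambda_{\alpha,k}$ over $\lambda_{\alpha,k}$. Its stable manifold is a thimble $\Lambda_{\alpha,k}^-$, whose path eventually goes vertically downwards. Write
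\[
Y_{\alpha,k} = \phi_\alpha^{-1}(\Lambda^-_{\alpha,k}), \qquad N_{\alpha,k} = Y_{\alpha,k} \times \Lambda_{\alpha,k} \subset E^- \times E.
\]

Let $H_M$ be a function of $\rho_M$ which equals $\epsilon\rho_M$ near $\partial E$, and is supported in a thin collar. Define
\begin{equation}
G_\alpha = \delta F_\alpha + H_M, \qquad g_\alpha = \phi^1_{G_\alpha} \circ \phi_\alpha,
\end{equation}
and let $\Gamma_\alpha^\delta \subset E^- \times E$ be the graph of $g_\alpha$.

The {\em size} of $x \in E$ is $\max(|\re\,\pi(x)|,|\im\,\pi(x)|)$. Let $E_R$ be the compact set of points of size $\leq R$. We fix $B$ so large that all the data introduced so far take their standard form at points of size $\geq B$. In particular, $L_i$, $\Lambda_{\alpha,k}$ and $Y_{\alpha,k}$ lie there over rays which point to the right, up, and down, respectively.

\subsection{Convergence of graphs}
The following is a version of the strong $\lambda$-lemma (compare \cite{deng}).

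\begin{lemma} \label{th:graphs}
Fix $R$. As $\delta \rightarrow \infty$, the submanifold $\Gamma_\alpha^\delta$ converges smoothly, with multiplicity one, to $\bigsqcup_k N_{\alpha,k}$ over $E_R \times E_R$. For a point of $\Gamma_\alpha^\delta \cap (E_R \times E_R)$ near $N_{\alpha,k}$, the associated flow line $x: [0,1] \rightarrow E$ of $G_\alpha$ satisfies
\begin{equation} \label{eq:action-estimate}
\int_0^1 -x^*\theta_E + G_\alpha(x)\, dt = \delta\, b_{\alpha,k} + O(1).
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\phi_\alpha = \mathit{id}$. We may also omit $H_M$: the collar is invariant under the flow, and for large $\delta$, a flow line in it cannot have both endpoints in $E_R$.

Near $p_k$, take coordinates in which the stable and unstable manifolds are coordinate subspaces, and the flow of $F_\alpha$ is
\[
\dot\xi = (-A_1 + a_1(\xi,\eta))\xi, \qquad \dot\eta = (A_2 + a_2(\xi,\eta))\eta,
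\]
with $A_1,A_2$ positive definite and $a_1(0) = a_2(0) = 0$. Consider solutions on $[0,T]$, with $\xi(0)$ and $\eta(T)$ prescribed in a small ball. Variation of constants (forwards for $\xi$, backwards for $\eta$) turns this into a fixed point problem in $C^0([0,T])$. On a small ball, that problem is a contraction, with bounds independent of $T$. Hence, it has a unique small solution, and each derivative of the solution with respect to $(\xi(0),\eta(T))$ is bounded independently of $T$. The equations also show that
\begin{equation} \label{eq:decay}
|\xi(t)| \leq e^{-ct}|\xi(0)|, \qquad |\eta(t)| \leq e^{-c(T-t)}|\eta(T)|
\end{equation}
for some $c>0$. Therefore, $(\eta(0),\xi(T))$ goes to zero as a function of $(\xi(0),\eta(T))$, uniformly and hence with all derivatives. This is the desired convergence near $(p_k,p_k)$.

Now take a flow line of $F_\alpha$, of duration $\delta$, with endpoints in $E_R$. Since $F_\alpha$ is constant along it and $\im(w_\alpha \circ \pi)$ is monotone, it stays in a fixed compact set. Let $D_k$ be the coordinate neighbourhood used above, and $D_k' \subset D_k$ a much smaller one. The time spent outside $\bigcup_k D_k'$ is bounded independently of $\delta$, because $\im(w_\alpha \circ \pi)$ grows at a definite rate there. The flow line can visit only one $D_k'$, because the $b_{\alpha,k}$ are distinct. It cannot leave $D_k$ between two visits, because that would increase $\im(w_\alpha \circ \pi)$ by more than its oscillation on $D_k'$. Hence, there is a $t_0$, independent of $\delta$, such that the flow line lies in $D_k$ during $[t_0,\delta-t_0]$. The first claim follows by applying the flow for times $\mp t_0$ to the two factors in the local statement. By \eqref{eq:decay}, the flow line has bounded length, and $F_\alpha - b_{\alpha,k}$ is exponentially small along it. This gives \eqref{eq:action-estimate}.
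\end{proof}

\section{Lagrangian Floer cohomology}
Consider exact Lagrangian submanifolds which, outside $E_B$, lie over pairwise disjoint paths going from the boundary of the square $\pi(E_B)$ to infinity. We use inhomogeneous terms supported in $E_B \setminus \partial E$, and almost complex structures which are standard outside $E_B$. Any Floer strip or polygon $u$ then remains in $E_B$. Indeed, $\pi(u)$ is bounded, and holomorphic outside the square. Each component of the complement of the square and the paths is unbounded. The part of the image lying in such a component is open and closed, hence empty, and the open mapping theorem implies the claim. The maximum principle for $\rho_M$ keeps $u$ away from $\partial E$. Hence, Floer cohomology and triangle products are defined for such Lagrangian submanifolds.

\begin{lemma} \label{th:thimble}
Let $\Lambda = \Lambda_{\alpha,k}$.

(i) $\HF^*(\Lambda,L_j)$ vanishes for $j<k$, and is one-dimensional for $j = k$.

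(ii) Let $Y$ be either $L_j$ for some $j>k$, or any one of the $Y_{\beta,l}$. Then the product
\begin{equation} \label{eq:product}
\HF^*(L_k,Y) \otimes \HF^*(\Lambda,L_k) \longrightarrow \HF^*(\Lambda,Y)
\end{equation}
is an isomorphism.
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{eq:disjoint}, since $\Lambda$ and $L_k$ meet transversally at $p_k$.

For (ii), modify $\lambda_{\alpha,k}$ outside the square, so that it turns right and ends horizontally. By the observation above, replacing $\Lambda$ with the thimble $L^1$ over the new path does not affect \eqref{eq:product}. There is an isotopy of thimbles $L^\tau$, $\tau \in [0,1]$, from $L^0 = L_k$ to $L^1$, whose paths are horizontal for $\re \geq B'$, at heights $o(\tau)$ which increase with $\tau$. Their ends never meet that of $Y$, because $o_j < o_k$ for $j>k$.

Consider the Cauchy-Riemann equation with moving boundary condition $L^{\tau(z)}$, where $\tau$ is nonincreasing with respect to the boundary orientation. Let $v = \pi(u)$. If $\re(v)$ had a maximum $>B'$, it would lie on the boundary. By the Hopf Lemma and the Cauchy-Riemann equation, $\im(v)$ would then have positive derivative along the boundary at that point, which is impossible. Hence, $\re(v) \leq B'$. The ordinary maximum principle, with Neumann conditions on the vertical ray, bounds $v$ in the other three directions. The isotopy is exact, and only a compact part of it is involved, so we also get energy bounds. The moduli spaces therefore have the usual compactness properties.

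Strips of this kind define continuation maps $\HF^*(L^\tau,Y) \rightarrow \HF^*(L^{\tau'},Y)$ for $\tau \leq \tau'$, which are compatible with composition. Suppose that $\tau$ and $\tau'$ are close to a given $\tau_0$. Then the equation is a small perturbation of Floer's equation for $(L^{\tau_0},Y)$, whose only index zero solutions are the stationary ones. By Gromov compactness and the implicit function theorem, the continuation map is a bijection on generators. By compactness of $[0,1]$, the map for $(\tau,\tau') = (0,1)$ is an isomorphism.

Finally, a disc with one output and the same moving boundary condition defines an element $q \in \HF^*(L^1,L_k)$. By gluing, the product with $q$ is the continuation map. Since $\HF^*(L^1,L_k)$ is one-dimensional, \eqref{eq:product} is an isomorphism.
\end{proof}

\section{Seams}

\subsection{The equations\label{subsec:equations}}
The structures in \eqref{eq:oc} come from the following Riemann surfaces $S$, which we equip with seams:
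\begin{itemize}
\item[(i)] For $\scrA$, discs with boundary punctures, and no seam.
\item[(ii)] For $\scrP_\alpha$, the strip $\bR \times [0,1]$ with boundary points removed. There is one seam $\bR \times \{1/2\}$, labeled by $\alpha$.
\item[(iii)] For the closed string complex, the cylinder $\bR \times S^1$, with seams $\bR \times \{\alpha/r\}$.
\item[(iv)] For the open-closed string map, the closed unit disc with the following points removed: the centre, which is the output; the points $e^{2\pi i\alpha/r}$, which are the inputs from $\scrP_\alpha$; and any number of further, moving, boundary points, which are inputs from $\scrA$. The seams are the radii ending at $e^{2\pi i \alpha/r}$.
\end{itemize}
Boundary components are labeled by the $L_i$. By directedness, only finitely many families of surfaces occur. We choose the ends so that each seam is a line $\{t = \text{\it constant}\}$ in them. The direction of increasing $t$ distinguishes a lower and an upper side of the seam. Cutting $S$ along the seams yields its {\em patches}.

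\begin{setup} \label{th:data}
A perturbation datum $(J,K)$ consists of a family $J$ of almost complex structures, and an inhomogeneous term $K$, both defined on the patches. Here, $K$ takes values in functions with compact support in $E \setminus \partial E$. It vanishes near the seams, and satisfies the usual conditions along $\partial S$ and over the ends. We consider maps $u$ from the patches to $E$, with boundary values in the $L_i$, and such that
\begin{equation} \label{eq:cr}
(du - X_K)^{0,1} = 0, \qquad u_+ = g_\alpha(u_-) \;\text{ along the $\alpha$-th seam.}
\end{equation}
Here, $u_-$ and $u_+$ are the values on the lower and upper side. The datum is {\em matched} if $J$ becomes smooth across each seam, after identifying the two sides by $g_\alpha$.
\end{setup}

Matched data are a way of writing the equations from \cite[Section 7c]{II}. To see that, let $\tau_\alpha$ be a function which rises from $0$ to $1$ across a thin band on the upper side of the seam, and replace $u$ by $\phi_{G_\alpha}^{\tau_\alpha - 1}(u)$ on that band. The new map has monodromy $\phi_\alpha$ across the seam, and solves an equation with the additional inhomogeneous term $G_\alpha\, d\tau_\alpha$. The one-form $\sum_\alpha d\tau_\alpha$ is closed, and vanishes along $\partial S$. In \cite{II}, such one-forms are normalized to be constant multiples of $dt$ on the ends. That amounts to adding the derivative of a function which vanishes on $\partial S$, and is achieved by another substitution of the same kind. Hence, matched data define \eqref{eq:oc}.

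Unmatched data are allowed as well. Folding along a seam turns \eqref{eq:cr} locally into an equation for a map to $E^- \times E$, with Lagrangian boundary condition $\Gamma_\alpha^\delta$. The local analysis is therefore standard (see \cite{ww}). Replacing $\Gamma_\alpha^\delta$ by $\bigsqcup_k N_{\alpha,k}$ gives the {\em cut problem}. In it, the patches are independent of each other once a label $k$ has been chosen for each seam. They have boundary conditions $Y_{\alpha,k}$ on the lower side of the seam, and $\Lambda_{\alpha,k}$ on the upper side.

We fix consistent inhomogeneous terms $K$, independent of $\delta$, such that all generators of the cut problem are nondegenerate. After enlarging $B$, they are supported in $E_B$. To achieve transversality for a given $\delta$, one may have to perturb $K$ away from the ends, by an arbitrarily small amount. This affects none of the estimates, and will not be mentioned again.

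\subsection{The filtration}
Write $\CF^*$ for the complex underlying the right hand side of \eqref{eq:oc}.

\begin{lemma} \label{th:generators}
For large $\delta$, all generators lie in $E_B$ and are nondegenerate. Those of $\scrP_\alpha(i,j)$ and $\CF^*$ correspond bijectively to the generators of, respectively,
\[
\bigoplus_k \CF^*(\Lambda_{\alpha,k},L_j) \otimes \CF^*(L_i,Y_{\alpha,k})
\quad\text{and}\quad
\bigoplus_{\bfk} \bigotimes_\alpha \CF^*(\Lambda_{\alpha,k_\alpha},Y_{\alpha+1,k_{\alpha+1}}).
\]
A generator with label $k$, respectively $\bfk$, has action $\delta\, b_{\alpha,k} + O(1)$, respectively $\delta\, b(\bfk) + O(1)$.
\end{lemma}

\begin{proof}
On the invariant region $|\re\,\pi| > B$, each $g_\alpha$ covers translation by $i\delta$. If $\delta > o_1 - o_m$, no generator meets that region. Hence, a generator of $\scrP_\alpha(i,j)$ has its endpoints in $E_B$, and then so do both of its halves. For a closed orbit, note that $\im(\pi)$ is increased by the flows of the $G_\alpha$, and preserved by all the other maps involved, as long as its absolute value exceeds $B$. An orbit which reached $\im(\pi) > B$, or $\im(\pi) < -B$, could therefore not close up. Everything else follows from Lemma \ref{th:graphs}.
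\end{proof}

Stokes' theorem bounds the energy of a solution of \eqref{eq:cr}:
\begin{equation} \label{eq:energy}
0 \leq \mathit{Energy}(u) \leq A(\text{\it output}) - \textstyle\sum A(\text{\it inputs}) + C_0.
\end{equation}
Here, $A$ is the action. The constant $C_0$ comes from the curvature of $K$, and is independent of $J$ and $\delta$. The actions of the generators of $\scrA$ are also independent of $\delta$. Hence, for large $\delta$, the structure maps of $\scrP_\alpha$ cannot decrease $b_{\alpha,k}$. Likewise, neither the differential of $\CF^*$ nor the open-closed string map can decrease $b(\bfk)$. We get finite filtrations, whose graded pieces are bimodules $\gr_k \scrP_\alpha$ and complexes $\gr_{\bfk} \CF^*$. Because the numbers \eqref{eq:weights} are distinct, the graded pieces of the open-closed string map are
\begin{equation} \label{eq:graded-oc}
\CC_*(\scrA,\gr_{k_r}\scrP_r \otimes_{\scrA} \cdots \otimes_{\scrA} \gr_{k_1}\scrP_1) \longrightarrow \gr_{\bfk}\CF^{*+n}.
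\end{equation}
All solutions which contribute to the graded pieces have energy bounded independently of $\delta$.

\subsection{The compactness argument}
We will use the Monotonicity Lemma \cite[Propositions 4.3.1 and 4.7.2]{sikorav}, in the following form. Take a tamed almost complex manifold and a Lagrangian submanifold, with bounded geometry. There are $r_0,c_0>0$, depending only on the bounds, with this property: a nonconstant curve through a point, whose boundary within the $r_0$-ball about that point lies on the Lagrangian submanifold, and which is proper over that ball, has area $\geq c_0$ in it.

\begin{lemma} \label{th:compactness}
Fix a surface $S$, a datum $(J,K)$ which need not be matched, and an energy bound $\mathsf{E}$.

(i) For each large $\delta$, the solutions of \eqref{eq:cr} with energy $\leq \mathsf{E}$ lie in a compact subset of $E \setminus \partial E$. The same holds for compact families of data.

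(ii) For fixed $(J,K)$, that subset can be chosen independently of $\delta \gg 0$.
\end{lemma}

\begin{proof}
Enlarge $B$ so that $J$ is standard outside $E_B$. Near $\partial E$, the function $\rho_M(u)$ is subharmonic on each patch, and $\partial_t \rho_M(u) = -\theta_M(\partial_s u)$. Since $g_\alpha$ preserves $\rho_M$ and $\theta_M$ there, $\rho_M(u)$ is $C^1$ across the seams, hence subharmonic on $S$. This keeps $u$ out of a fixed neighbourhood of $\partial E$. Similarly, where $|\re\,\pi(u)| > B$, the function $\re\,\pi(u)$ is harmonic across the seams, and satisfies Neumann conditions along $\partial S$. Hence, $|\re\,\pi(u)| \leq B$. Over that strip in the base, all our data have bounded geometry, by translation invariance at infinity.

We now prove (ii). The constants below will be independent of a large number $R$, which is chosen at the end. We take $\delta$ so large that $\Gamma_\alpha^\delta$ is close to $\bigsqcup_k N_{\alpha,k}$ over $E_{R+1} \times E_{R+1}$. On that region, its geometry is then bounded independently of $R$ and $\delta$.

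{\em Oscillation in a chart.} Cover $S$ by small discs and half-discs $D'$, contained in larger concentric ones $D$. We use finitely many, together with their $s$-translates on the ends. Each $D$ should be either disjoint from the seams, or centered on one. In the second case, fold $u$ into a map to $E^- \times E$, and define its size as the maximum over the two components. We claim that there is a constant $C_1$ such that:
\begin{equation} \label{eq:oscillation}
\parbox{.85\textwidth}{if $u$ has size $h \leq R - C_1$ at one point of $D'$, then it has size $\leq h + C_1$ on all of $D'$.}
\end{equation}
The graph of $u|D$ is a pseudo-holomorphic curve in $D \times E$ or $D \times E^- \times E$, whose area is bounded in terms of $\mathsf{E}$. If \eqref{eq:oscillation} failed, there would be points in $D'$ where the size is $h+1,\dots,h+\lfloor C_1 \rfloor-1$. Small balls around the corresponding points of the graph are disjoint, and lie in the region with bounded geometry. Each of them contains area $\geq c_0$. For large $C_1$, this is a contradiction.

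{\em The ends.} On an end of $S$, let $h(s)$ be the maximal size of $u$ on the slice $\{s = \text{\it constant}\}$. If $S$ is a strip or cylinder, consider all of it as an end. We claim that there is a $c>0$ such that
\begin{equation} \label{eq:slice}
B+2 \leq h(s) \leq R \;\; \Longrightarrow \;\; \textstyle\int |\partial_s u(s,t)|^2\, dt \geq c.
\end{equation}
The seams divide the slice into segments. The endpoints of each segment lie on, or very close to, a pair of Lagrangian submanifolds of type $(L_i,L_j)$, $(L_i,Y)$, $(\Lambda,L_j)$ or $(\Lambda,Y)$. In each case, the two associated rays are a positive distance apart. A segment which reaches size $B+2$ either meets $E_{B+1}$, or else essentially connects those rays. Either way, it has a definite length outside $E_B$. Since $|\partial_s u| = |\partial_t u|$ there, \eqref{eq:slice} follows.

For $|s| \gg 0$, we have $h(s) < B+2$. An interval on which $h$ lies between $B+2$ and $R$ has length $\leq \mathsf{E}/c$, by \eqref{eq:slice}. By \eqref{eq:oscillation}, $h$ can grow only by a bounded amount along such an interval. Hence, if $R$ is large, $h$ is bounded on the ends, by a constant independent of $R$.

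{\em The compact part.} Each seam runs into an end. Starting from there, and applying \eqref{eq:oscillation} to a chain of charts centered on the seam, we bound $u$ on both sides of it. Finitely many further applications bound $u$ everywhere. The total number of steps is independent of $R$, so we can choose $R$ large enough for all of them to be valid. This proves (ii).

For (i), all of $\Gamma_\alpha^\delta$ has bounded geometry over the strip, so \eqref{eq:oscillation} holds without restriction on $h$. The inequality \eqref{eq:slice} holds once $h(s)$ exceeds a constant depending on $\delta$. Indeed, if the integral was small, the whole slice would be far out in imaginary direction. On a strip-like end, that contradicts the boundary conditions. On a cylindrical end, it contradicts the fact that the seams translate by a total of $ir\delta$. The rest of the argument is unchanged.
\end{proof}

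\subsection{Cutting along the seams}
We only need to pass to the limit for four surfaces: the strip; the cylinder; the strip with one puncture on $\bR \times \{1\}$, which defines $\mu^{1;1;0}$; and the disc with no inputs from $\scrA$. The last-mentioned one defines the restriction of \eqref{eq:graded-oc} to chains of length zero. In the next statement, we ignore shifts in the grading.

\begin{proposition} \label{th:cut}
For large $\delta$, and regular matched data, there are isomorphisms
\begin{align}
& H^*(\gr_k \scrP_\alpha(i,j)) \iso \HF^*(\Lambda_{\alpha,k},L_j) \otimes \HF^*(L_i,Y_{\alpha,k}), \label{eq:gr-p} \\
& H^*(\gr_{\bfk} \CF^*) \iso \textstyle\bigotimes_\alpha \HF^*(\Lambda_{\alpha,k_\alpha},Y_{\alpha+1,k_{\alpha+1}}). \label{eq:gr-cf}
\end{align}
Up to sign, these identify $\mu^{1;1;0}$ with the triangle product on the first factor of \eqref{eq:gr-p}. They also identify the map induced by \eqref{eq:graded-oc} on $\bigotimes_\alpha \gr_{k_\alpha}\scrP_\alpha(i_{\alpha-1},i_\alpha)$ with the tensor product of the triangle products
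\begin{equation} \label{eq:sectors}
\HF^*(L_{i_\alpha},Y_{\alpha+1,k_{\alpha+1}}) \otimes \HF^*(\Lambda_{\alpha,k_\alpha},L_{i_\alpha}) \longrightarrow \HF^*(\Lambda_{\alpha,k_\alpha},Y_{\alpha+1,k_{\alpha+1}}).
\end{equation}
\end{proposition}

\begin{proof}
{\em The cut problem.} On the four surfaces, fix data $(J^{\mathit{cut}},K^{\mathit{cut}})$, independent of $\delta$, which are regular for the cut problem. The Hamiltonians on the ends should be those chosen before. The strip is cut into two strips, and the cylinder into $r$ strips. In an index one solution, all but one of these are stationary. Hence, we get the tensor product differentials. The punctured strip is cut into a triangle and a strip, and the latter contributes a continuation isomorphism. The disc is cut into $r$ sectors. Each of them is a triangle, with boundary conditions $(\Lambda_{\alpha,k_\alpha},L_{i_\alpha},Y_{\alpha+1,k_{\alpha+1}})$ in positive order. So the statement holds for the cut problem.

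{\em Large $\delta$.} Use the same unmatched data in \eqref{eq:cr}. Take a sequence of solutions with $\delta \rightarrow \infty$, which contribute to the graded pieces; they have index $1$ for the differentials, and index $0$ otherwise. Their energy is bounded, so they lie in a fixed compact set, by Lemma \ref{th:compactness}(ii). There, the seam conditions converge smoothly, by Lemma \ref{th:graphs}. Gromov-Floer compactness yields a subsequence which converges to a broken solution of the cut problem. Exactness excludes bubbling. Regularity of the cut problem and the index condition exclude breaking. Conversely, by the implicit function theorem, each rigid solution of the cut problem has a unique nearby solution of \eqref{eq:cr}, which is regular. Hence, for large $\delta$, the relevant moduli spaces are in bijection with those for the cut problem. A further small perturbation of the data makes all other moduli spaces regular as well, without changing that conclusion.

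{\em Signs.} The moduli spaces for \eqref{eq:cr} are oriented by deforming $J$ to a matched family, which is a contractible choice. Those for the cut problem are oriented using {\em Spin} structures. Deforming the seam condition identifies the determinant lines, so we can consider the ratio of the two orientations. It is defined, and locally constant, on the space of all linear data with given limits, whether or not those come from a map to $E$. Since $L_i$, $\Lambda_{\alpha,k}$ and $Y_{\alpha,k}$ are contractible, we can fix trivializations of their tangent bundles. The path in $N_{\alpha,k}$ along a seam is a contractible choice. Each patch is a disc, so the components of the space of linear data are classified by one relative Chern number for each patch. These numbers are changed by gluing in bundles over spheres, for which both conventions use the complex orientation. Hence, the ratio depends only on the surface and the limits. It is also multiplicative under gluing. For strips and cylinders, it therefore has the form $e(x_-)e(x_+)$, and we absorb the signs $e(x)$ into the identification of generators. After that, it is constant for each of the other two surfaces.

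{\em Matched data.} Now fix a large $\delta$, and interpolate between the unmatched and matched data. Lemma \ref{th:compactness}(i) provides the necessary compactness. On strips and cylinders, only $J$ changes. The resulting continuation maps, their inverses, and the homotopies between them preserve the action filtration, hence induce isomorphisms on the cohomology of the graded pieces. On the other two surfaces, the interpolation has curvature bounded independently of $\delta$. By \eqref{eq:energy}, it yields filtered chain homotopies. This transfers the statement to matched data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:oc}]
It is enough to show that each map \eqref{eq:graded-oc} is a quasi-isomorphism. By Proposition \ref{th:cut} and Lemma \ref{th:thimble}, the bimodules $\scrQ_\alpha = \gr_{k_\alpha}\scrP_\alpha$ satisfy the assumptions of Lemma \ref{th:yoneda}. We may therefore restrict \eqref{eq:graded-oc} to the subcomplex \eqref{eq:inclusion}. On the cohomology of that subcomplex, it is the tensor product of the maps \eqref{eq:sectors}, with $i_\alpha = k_\alpha$. These are isomorphisms, by Lemma \ref{th:thimble}(ii).
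\end{proof}

\section{Rotations and translations at infinity}

\subsection{An exact sequence}
For $k \geq 1$ and $\gamma \in (2\pi(k-1),2\pi k)$, \cite[Lemma 6.12]{II} defines a map from $\HF^*(E,\gamma,\epsilon)$ to $\HF^*(\nu^k,\delta,\epsilon)$. It is induced by the inclusion of the generators which lie inside a barrier circle.

\begin{proposition} \label{th:les}
For any $\delta \neq 0$ and admissible $\epsilon$, that map fits into a long exact sequence
\[
\cdots \rightarrow \HF^*(E,\gamma,\epsilon) \longrightarrow \HF^*(\nu^k,\delta,\epsilon) \longrightarrow \HF^{*+2k-1}(\mu^k,\epsilon) \rightarrow \cdots
\]
\end{proposition}

A sequence of this kind is stated without proof in \cite[Section 6d]{II}. The third term is indexed differently there; our indexing agrees with \cite[Lemma 6.17]{II}. The argument follows \cite{mclean} and \cite[Lemma 5.4]{II}.

\begin{proof}
{\em The base.} Take a circle $Z$ around the origin, so that the fibration is flat near $Z$ and outside it. Represent $\nu^k$ as the time-one map of a function of $\varrho = |\pi|$, with angular speed $2\pi k + \vartheta(\varrho)$. That speed should equal $\gamma$ from a neighbourhood of $Z$ up to a large radius $\varrho_1 + |\delta|$. After that, $\vartheta$ increases to $0$. Perturb by the Hamiltonian
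\[
H_M + \delta\,\chi(\varrho/\varrho_1)\,\re(\pi),
\]
reparametrized in time as in Section \ref{subsec:equations}. Here, $\chi$ vanishes on $[0,1/2]$, and equals $1$ on $[1,\infty)$. Outside $Z$, the perturbed automorphism covers a map $g$ of the base. The perturbation moves points by a distance bounded independently of $\varrho_1$. Hence, for large $\varrho_1$, there are no fixed points of $g$ between $Z$ and radius $\varrho_1 + |\delta|$. Beyond that radius,
\[
g(y) = e^{i\vartheta(|y|)}y + i\delta.
\]
Its fixed points correspond to solutions of $\ell(\varrho) = |\delta|$, where $\ell(\varrho) = 2\varrho\,|\sin(\vartheta(\varrho)/2)|$. If $\vartheta$ increases steeply enough, there is exactly one solution, and it satisfies $\vartheta \in (-\pi,0)$ and $\ell' < 0$. At the fixed point, $Dg$ is a shear of magnitude $\varrho\vartheta' > 0$, followed by a rotation by $\vartheta$. One computes that
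\[
\det(1 - Dg) = 2\,|\sin(\vartheta/2)|\,\ell' < 0,
\]
so $Dg$ has positive real eigenvalues. The shear turns vectors by an angle in $[0,\pi)$, and the rotation by one in $(-\pi,0)$, so the eigenvectors do not wind. Taking the $k$ full rotations into account, the associated orbit $y_0$ has degree $1-2k$. It winds $k$ times around $Z$.

To make the generators nondegenerate, add a small perturbation with two parts. One is supported inside $Z$. The other is supported over a neighbourhood of $y_0$. Over a smaller neighbourhood $V$, it is a time-dependent function on the fibre, in the flat trivialization along $y_0$. Near $Z$ and outside it, we use almost complex structures which split with respect to the flat connection. Their horizontal part is a family $j_t$ of complex structures on the base, which equals $i$ near $Z$.

{\em The barrier.} Use the flow which defines $\nu^k$ to turn twisted loops into closed ones. Near $Z$, the projection $v$ of a Floer trajectory then satisfies $\partial_s v + i(\partial_t v - \gamma i v) = 0$. Let $\bar\omega$ be a nonnegative rotationally invariant two-form of total area $1$, supported near $Z$ and positive along it. By Stokes,
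\[
0 \leq \int \bar\omega(\partial_s v,\partial_t v - \gamma i v)\, ds \wedge dt = \bar{A}_- - \bar{A}_+.
\]
Here, $\bar{A}_\pm$ is $0$ if the corresponding limit lies inside $Z$, and $\gamma/2\pi - k < 0$ if it lies over $y_0$. Equality forces $v$ to avoid $Z$. Hence, the inner generators span a subcomplex. Its differential counts trajectories inside $Z$, so it computes $\HF^*(E,\gamma,\epsilon)$, as in \cite[Lemma 6.12]{II}. The differential of the quotient counts trajectories outside $Z$.

{\em The quotient.} Take such a trajectory, and return to twisted loops. Let $X_t$ be the Hamiltonian vector field on the base, and $a = \partial_t v - X_t$. Then $\partial_s v + j_t(a - e) = 0$, where $e$ is the horizontal part of the small perturbation. Note that $e$ vanishes over $V$. Both limits of $v$ are $y_0$, so
\begin{equation} \label{eq:base-energy}
0 = \int \omega_{\bC}(\partial_s v,a)\, ds \wedge dt = \int \langle a - e, a \rangle\, ds \wedge dt \geq \frac12 \int \big(|a|^2 - |e|^2\big)\, ds \wedge dt.
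\end{equation}
There is a $c>0$ such that $\int |a|^2\, dt \geq c$ for every twisted loop outside $Z$ which leaves $V$. This follows from the Arzel\`a-Ascoli theorem, because $y_0$ is the only orbit, and $g$ is a translation at infinity. Choose the perturbation so small that $|e|^2 < c$. Then, each value of $s$ makes a nonnegative contribution to the right hand side of \eqref{eq:base-energy}, which is positive unless $a(s,\cdot) = 0$. Therefore, $v(s,t) = y_0(t)$. The same estimate shows that all outer generators lie over $y_0$.

The trajectories in question are thus exactly the Floer trajectories for $\mu^k$ in the fibre. Their linearized operators are block triangular, and the base block is invertible, so regularity and orientations agree with those in the fibre. Hence, the quotient complex is the Floer complex of $\mu^k$, with degrees raised by $1-2k$.
\end{proof}

\subsection{Conclusion}
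We use the following facts from \cite{II}. First, for $\delta \gg 0$ and any $\epsilon$, there is a quasi-isomorphism $\scrP_{\nu^{-1},\delta,\epsilon} \htp \scrS$ \cite[Section 7e]{II}. Second, there are dualities \cite[Sections 6c and 2c]{II}
\begin{align*}
& \HF^*(\phi^{-1},-\delta,-\epsilon) \iso \HF^{2n-*}(\phi,\delta,\epsilon)^\vee, \\
& \CC_*(\scrA,\scrQ \otimes_{\scrA} \scrP)^\vee \iso \mathit{hom}_{[\scrA,\scrA]}(\scrP,\scrQ^\vee).
\end{align*}
Third, for $\gamma_- \in (0,2\pi)$ and $\gamma \in (2\pi,4\pi)$, there is an exact sequence \cite[Lemma 5.4]{II}
\begin{equation} \label{eq:wall}
\cdots \rightarrow \HF^*(E,\gamma_-,\epsilon) \longrightarrow \HF^*(E,\gamma,\epsilon) \longrightarrow H^*(S^1) \otimes \HF^{*+2}(\mu,\epsilon) \rightarrow \cdots
\end{equation}
For small $\epsilon>0$, its first term is $H^*(E)$, and its second map has a splitting over $H^0(S^1) \otimes \HF^{*+2}(\mu,\epsilon)$ \cite[Propositions 5.5 and 5.6]{II}.

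\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Theorem \ref{th:oc} with $r = k+1$, all $\phi_\alpha = \nu^{-1}$, and parameters $(-\delta/r,-\epsilon/r)$. This gives
\[
\HH_*(\scrA,\scrS^{\otimes_{\scrA} k+1}) \iso \HF^{*+n}(\nu^{-k-1},-\delta,-\epsilon).
\]
Since $\scrS^\vee \htp \scrA[n]$, the dual of this isomorphism is \eqref{eq:main-iso}. Part (ii) follows by applying Proposition \ref{th:les} to $\nu^{k+1}$.

In \cite[Section 7e]{II}, $\Xi$ is defined as the composition of three maps: the splitting of \eqref{eq:wall}; the map $\HF^*(E,\gamma,\epsilon) \rightarrow \HF^*(\nu^2,\delta,\epsilon)$ from Proposition \ref{th:les}; and \eqref{eq:main-iso}. The first of these is injective, and the other two combine to the map in \eqref{eq:main-les}. Part (iii) now follows from exactness of that sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{th:hochschild}]
Take $k = 0$ in \eqref{eq:main-les}, and use $\HF^*(E,\gamma,\epsilon) \iso H^*(E)$.
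\end{proof}

\begin{proof}[Proof of Corollary \ref{th:pencil}]
Here, the Reeb flow on $\partial M$ has period $1$, and $\mu$ is the boundary twist. By \cite[Lemma 4.4]{II}, $\HF^*(\mu^j,\epsilon) \iso \HF^{*-2j}(\mathit{id},\epsilon-j)$. Take $\epsilon \in (1,2)$. Then, as in \cite[Example 4.5]{II},
\[
\HF^{*+2}(\mu,\epsilon) \iso H^*(M), \qquad \HF^{*+3}(\mu^2,\epsilon) \iso H^{*-1}(M,\partial M).
\]
The second group vanishes for $* \leq 1$, so \eqref{eq:main-les} yields $\HF^0(E,\gamma,\epsilon) \iso \Nat_1^0$. By the proof of \cite[Proposition 5.8]{II}, $\HF^*(E,\gamma_-,\epsilon)$ is computed by a Morse complex of $E$, together with additional generators in degrees $\geq 2$. Hence, \eqref{eq:wall} gives an exact sequence
\[
0 \rightarrow H^0(E) \longrightarrow \Nat_1^0 \longrightarrow H^0(M).
\]
The same Proposition provides a preimage of $1 \in H^0(M)$, and that is the definition of $\sigma$.
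\end{proof}

\begin{remark}
Two identifications have not been attempted. We have not shown that the connecting map in Corollary \ref{th:hochschild} is the one obtained by counting pseudo-holomorphic sections of $\pi$. Nor have we compared the image of $1 \in H^0(E)$ in $\Nat_1^0$ with the transformation $\rho$ from \cite[Lemma 1.1]{II}. Neither is needed for the statements above.
\end{remark}

\end{document}
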